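\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\actson}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\AP}{AP}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Sofic Entropy and Orbit Equivalence Superrigidity}
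\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that completely positive entropy forces superrigidity for actions of product groups. Entropy is taken in the presence of the action, along a product sofic approximation. For a nonamenable product of two infinite groups, we prove that every cocycle into a hyperbolic or Haagerup group descends, modulo a finite subgroup, to the outer Pinsker factor. For a product of two torsion-free nonamenable linear groups, every action of completely positive entropy is orbit equivalence superrigid. For a product of two nonabelian free groups, every such action is $W^*$-superrigid. No deformation of the action is assumed, and there need not be one: we construct actions of completely positive entropy whose crossed products have property (T).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies what the entropy of a probability measure-preserving action says about its orbits. For an infinite amenable group it says nothing, because all free ergodic actions are orbit equivalent \cite{OW}. Bowen \cite{Bow} and Kerr--Li \cite{KL} extended entropy to sofic groups, and there the situation changes. Hayes \cite{H1} proved that the Koopman representation of an action with completely positive entropy embeds in a multiple of the regular representation. If the group is nonamenable the action is therefore strongly ergodic, which is a property of its orbit equivalence class. He suggested that entropy should have further consequences for orbit equivalence. The spectral results have since been made relative \cite{H2} and extended to Rokhlin entropy \cite{Sew1}, and Seward \cite{Sew2} has proved Sina\v\i's factor theorem for all countable groups.

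The orbits of a Bernoulli shift can be far more rigid than strong ergodicity indicates. A free ergodic action $\Gamma\actson(X,\mu)$ is \emph{orbit equivalence superrigid} if every free action $\Lambda\actson(X',\mu')$ which is orbit equivalent to it, with $\Lambda$ any countable group, is conjugate to it through an isomorphism $\Gamma\cong\Lambda$. It is \emph{$W^*$-superrigid} if the same conclusion follows from $L^\infty(X)\rtimes\Gamma\cong L^\infty(X')\rtimes\Lambda$. Popa \cite{P07,P08} proved that, for Kazhdan groups and for nonamenable products of infinite groups, every cocycle of a Bernoulli shift into a countable group is cohomologous to a homomorphism. He deduced orbit equivalence superrigidity from this. His proof uses a continuous deformation which is built from the product structure of the measure. We show that, for product groups, a hypothesis on entropy can take the place of this deformation.

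Let $\Sigma$ be a sofic approximation of $\Gamma$. For a finite observable $\alpha$ on $X$, write $h_\Sigma(\alpha:X)$ for its entropy in the presence of $X$; the definition is recalled in Section \ref{S:sofic}. The \emph{outer Pinsker factor} is generated by the observables with $h_\Sigma(\alpha:X)\le0$. We say that a nontrivial action has \emph{completely positive outer entropy} if $h_\Sigma(\alpha:X)>0$ for every nonconstant $\alpha$. Bernoulli shifts and their nontrivial factors have this property \cite{Kerr2}, and it implies completely positive entropy in the sense of \cite{H1}.

We call a group \emph{$L^p$-proper} if, for some $1<p<\infty$, it has a proper affine isometric action on a space $L^p(M)$ whose linear part comes from a measure-preserving action on $M$. Hyperbolic groups, groups with the Haagerup property, and finite products of such groups are $L^p$-proper. Here is our main result.

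\begin{theorem}\label{T:main}
Let $\Gamma=\Gamma_1\times\Gamma_2$ be a product of countably infinite sofic groups with $\Gamma_1$ nonamenable, and let $\Sigma$ be a product of sofic approximations of $\Gamma_1$ and $\Gamma_2$. Let $\Gamma\actson(X,\mu)$ be ergodic, and let $c\colon\Gamma\times X\to\Lambda$ be a cocycle into a countable group. Assume one of the following.
\begin{enumerate}[(a)]
\item $\Lambda$ is $L^p$-proper.
\item $c$ comes from an orbit equivalence of free actions, and $\Gamma$ is $L^p$-proper.
\item $c$ comes from an orbit equivalence of free actions, and $\Gamma_1,\Gamma_2$ are both nonamenable and embed coarsely into Hilbert space.
\end{enumerate}
Then there are a finite subgroup $K\le\Lambda$ and a cocycle $c'$ cohomologous to $c$ such that $c'$ takes values in the normalizer $N(K)$, and its image in $N(K)/K$ is measurable with respect to the outer Pinsker factor.
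\end{theorem}

Nothing is assumed about $\Lambda$ in (b) and (c). In the next three corollaries, $\Gamma$ and $\Sigma$ are as in the first sentence of the theorem.

\begin{cor}\label{C:cocycle}
If $\Gamma\actson(X,\mu)$ has completely positive outer entropy, then every cocycle into a torsion-free $L^p$-proper group is cohomologous to a homomorphism.
\end{cor}

\begin{cor}\label{C:OE}
Suppose that $\Gamma$ is torsion-free. Suppose also that $\Gamma$ is $L^p$-proper, or that $\Gamma_1,\Gamma_2$ are both nonamenable and embed coarsely into Hilbert space. Then every action of $\Gamma$ with completely positive outer entropy is free and orbit equivalence superrigid.
\end{cor}

This applies to $F_2\times\ZZ$. By \cite{GHW} it also applies to every product of two countable, torsion-free, nonamenable linear groups. Combining it with a theorem of Popa--Vaes \cite{PV}, we obtain the following.

\begin{cor}\label{C:W}
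If $\Gamma_1,\Gamma_2$ are torsion-free non-elementary hyperbolic groups, then every action of $\Gamma$ with completely positive outer entropy is $W^*$-superrigid.
\end{cor}

The subgroup $K$ cannot be dropped from Theorem \ref{T:main}. For $K$ finite abelian, the quotient $K^\Gamma/K$ of a Bernoulli shift has a cocycle into $K$ which is not cohomologous to a homomorphism (compare \cite{P06}). Nor can the entropy hypothesis in Corollary \ref{C:cocycle} be weakened to mixing. Indeed, embed $F_2\times F_2$ as a lattice in $G=PSL_2(\mathbb R)^2$ and let it act on $G/\Lambda$, with $\Lambda$ a torsion-free irreducible lattice. This action is mixing, and its natural cocycle into $\Lambda$ does not untwist.

One might suspect that actions with completely positive entropy always carry some hidden deformation, to which Popa's argument applies. Our second theorem shows that they do not.

\begin{theorem}\label{T:Kazhdan}
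Let $\Gamma$ be an infinite Kazhdan group, and let $\Sigma$ be the sofic approximation given by a decreasing sequence of finite index normal subgroups with trivial intersection. There is a nonzero $\FF_2\Gamma$-module $A$ such that, with $X=\widehat A$ and $\mu$ the Haar measure:
\begin{enumerate}[(i)]
\item $\Gamma\actson(X,\mu)$ has completely positive outer entropy;
\item $A\rtimes\Gamma$ has property (T);
\item the diagonal is isolated among the ergodic self-joinings of $X$. In particular, $X$ is not a factor of a Bernoulli shift.
\end{enumerate}
\end{theorem}

Take $\Gamma$ to be a product of two torsion-free cocompact lattices in $Sp(2,1)$, and use product subgroups. Theorem \ref{T:Kazhdan} and Corollary \ref{C:W} then give a $W^*$-superrigid action of completely positive entropy whose crossed product $L(A\rtimes\Gamma)$ is a II$_1$ factor with property (T).

Let us compare these results with earlier work. Popa's theorem has been extended to Gaussian actions (see \cite{PS}) and to coinduced actions \cite{Dri}, in each case by means of a deformation special to the construction. Monod--Shalom \cite{MS} proved rigidity for general irreducible actions of products of negatively curved groups, under a mixing assumption on the \emph{other} action. Bowen--Tucker-Drob \cite{BTD} and Kerr--Li \cite{KL2} proved invariance of certain entropies under certain orbit equivalences. As far as we know, superrigidity has not previously been derived from a hypothesis on entropy alone. We do not recover the full range of targets allowed in Popa's theorem. We also do not treat sofic approximations which are not products, or Kazhdan groups which are not products.

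We now outline the proof. Reveal $x\in X$ along a sparse random family of cosets of $\Gamma_1$, and let $x'$ be a conditionally independent copy of $x$. The revealed information has small entropy, so $x$ and $x'$ are nearly independent over the Pinsker factor. After a zero entropy enlargement of this information, what remains hidden has regular spectrum. This step adapts the singular vector argument of \cite{H1,H2}; see also \cite{Sew1}.

Next, $x$ and $x'$ agree on the revealed cosets. Following Popa's spectral gap argument \cite{P08}, we show that $c(h,x)^{-1}c(h,x')$ converges as $h\in\Gamma_2$ runs through these cosets, and that the limit $w$ intertwines $c(\cdot,x)$ with $c(\cdot,x')$. Limits of this form are familiar from the cohomology of subshifts \cite{Sch}.

The main difficulty is that $w$ might escape to infinity as the cosets become sparser. We exclude this with a Poincar\'e inequality and an elementary fact about triangles in normed spaces. This is the only place where the geometry of the groups is used. A version of the weak mixing argument of \cite{P07,Fur} then finishes the proof.

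The actions in Theorem \ref{T:Kazhdan} are built from expander codes \cite{SS}. Parity check codes were used earlier in sofic entropy by Austin--Bowen--Shriver \cite{ABS}.

\section{Preliminaries}

\subsection{Notational Remarks}

Groups are countable and measure spaces are standard. Actions on probability spaces preserve the measure, and null sets are ignored. A \emph{finite observable} $\gamma$ is a measurable map to a finite set. We write $H(\gamma)$ for its Shannon entropy, and $\langle\gamma\rangle$ for the smallest invariant $\sigma$-algebra which makes it measurable.

For extensions $\Omega'\to Y$ and $\Omega\to Y$, we write $\Omega'\times_Y\Omega$ for the relatively independent joining. If $\cP$ is the $\sigma$-algebra of $Y$, then $\Omega^k_{\cP}$ is the joining of $k$ conditionally independent copies of $\Omega$ over $Y$.

The left regular representation is $\lambda$. For a finitely supported probability measure $\nu$ on $\Gamma$, put $\lambda(\nu)=\sum_g\nu(g)\lambda(g)$. By Kesten's theorem, a nonamenable subgroup supports such measures with $\|\lambda(\nu)\|$ arbitrarily small.

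A sequence of random variables with values in a countable set is \emph{tight} if for each $\eps>0$ there is a finite set which contains each of them with probability at least $1-\eps$. For real random variables we use bounded sets instead. The variables may be defined on different spaces.

A \emph{cocycle} satisfies $c(gh,x)=c(g,hx)c(h,x)$. The cocycles \emph{cohomologous} to $c$ are
\[c^f(g,x)=f(gx)^{-1}c(g,x)f(x),\qquad f\colon X\to\Lambda\text{ measurable}.\]
Given an orbit equivalence of free actions of $\Gamma$ and $\Lambda$, we identify the two spaces, write $s\cdot x$ for the action of $\Lambda$, and define $c$ by $c(g,x)\cdot x=gx$.

\subsection{Preliminaries on Sofic Groups}\label{S:sofic}

A \emph{sofic approximation} is a sequence of maps $\sigma_i\colon\Gamma\to\Sym(V_i)$, with $V_i$ finite, such that for all $g,h\in\Gamma$ and $k\ne e$, the proportion of $v\in V_i$ with
\[\sigma_i(g)\sigma_i(h)v=\sigma_i(gh)v\quad\text{and}\quad\sigma_i(k)v\ne v\]
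tends to $1$. The product of approximations of $\Gamma_1$ and $\Gamma_2$ acts coordinatewise on $V_i=V_i^1\times V_i^2$.

Let $\beta\colon X\to B$ be a finite observable, $F\subseteq\Gamma$ finite, and $\delta>0$. Let $\AP(\beta,F,\delta,\sigma_i)$ be the set of $\phi\colon V_i\to B$ such that, for uniformly random $v$, the law of $(\phi(\sigma_i(g)v))_{g\in F}$ is within $\delta$ in total variation of the law of $(\beta(gx))_{g\in F}$. Following \cite{Kerr1}, put
\[h_\Sigma(\alpha:X)=\inf_{\beta,F,\delta}\ \limsup_{i\to\infty}\frac1{|V_i|}\log\big|\{\pi\circ\phi:\phi\in\AP(\beta,F,\delta,\sigma_i)\}\big|.\]
Here $\beta$ ranges over finite observables with $\alpha=\pi\circ\beta$ for some map $\pi$. We call the words $\pi\circ\phi$ \emph{$\alpha$-names}.

\subsection{Preliminaries on Large Scale Geometry}

In the definition of an $L^p$-proper group $G$, the space $M$ is $\sigma$-finite, and properness means that $\{g:\|g\cdot0\|\le R\}$ is finite for every $R$. By Yu's theorem \cite{Yu}, a hyperbolic group $G$ has such an action on $\ell^p(G\times G)$ for all large $p$. A group with the Haagerup property has one for every $p$: realize a proper Hilbert space cocycle by Gaussian random variables. For products, take disjoint unions of the spaces $M$.

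A map $\Phi$ from $G$ to a Hilbert space is a \emph{coarse embedding} if $\|\Phi(g)-\Phi(h)\|$ is bounded on a set of pairs $(g,h)$ exactly when $g^{-1}h$ takes finitely many values on that set.

\section{Factors of Small Entropy in the Presence of a Product Decomposition}\label{S:small}

Throughout this section and the next, $\Gamma=\Gamma_1\times\Gamma_2$ and $\Sigma$ are as in Theorem \ref{T:main}, and $\Gamma\actson(X,\mu)$ is an arbitrary action.

Let $Z=[0,1]^{\Gamma_2}$, on which $\Gamma_1$ acts trivially and $\Gamma_2$ acts by the Bernoulli shift. Let $U=[0,1]^\Gamma$ be the Bernoulli shift of $\Gamma$. Write $\zeta\colon Z\to[0,1]$ and $u\colon U\to[0,1]$ for the coordinates at the identity. Set
\[\Omega=X\times Z,\qquad\widehat\Omega=\Omega\times U,\]
and let $\cX,\cZ,\cU$ be the $\sigma$-algebras of the three factors.

\begin{definition}
Let $\cF$ be an invariant $\sigma$-algebra of $\Omega$, and let $\delta\ge0$. A set $A\subseteq\Omega$ is \emph{$\delta$-cheap over $\cF$} if for every $\eps>0$ there is a finite observable $\gamma$ on $\widehat\Omega$ with $H(\gamma)<\delta+\eps$ such that $A$ is within $\eps$ in measure of a set in $\cF\vee\cU\vee\langle\gamma\rangle$. We write $\cl(\cF)$ for the family of $0$-cheap sets, and call $\cF$ \emph{closed} if $\cl(\cF)=\cF$.
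\end{definition}

This is a variant of Seward's outer Rokhlin Pinsker algebra \cite{Sew1}. The family $\cl(\cF)$ is invariant, contains $\cF$, and is closed under limits in measure. It is closed under finite Boolean operations because Shannon entropy is subadditive. So it is an invariant $\sigma$-algebra.

Moreover, $\cl(\cF)$ is closed. Indeed, an approximation to a set in $\cl(\cl(\cF))$ may be taken to involve only finitely many sets from $\cl(\cF)$. Each of these can in turn be approximated at an arbitrarily small cost in entropy.

Put $\Pi=\cX\cap\cl(\cZ)$. The following lemma is the only place in the proof of Theorem \ref{T:main} where soficity is used.

\begin{lemma}\label{L:Pi}
We have $\cl(\cZ)=\Pi\vee\cZ$. Moreover, $h_\Sigma(1_A:X)\le0$ for every $A\in\Pi$.
\end{lemma}

\begin{proof}
Fix a weakly mixing automorphism of $[0,1]$, and let $S$ apply it to every coordinate of $Z$. Then $S$ is ergodic on $Z$. Acting trivially on $X$ and $U$, it commutes with $\Gamma$ and preserves $\cZ$ and $\cU$. Hence it preserves $\cl(\cZ)$.

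Let $f\in L^2(\cl(\cZ))$ and $\varphi\in L^\infty(\cZ)$. By the mean ergodic theorem for $S$, the function $\EE(f\varphi\mid\cX)$ is measurable with respect to $\cl(\cZ)$, and so with respect to $\Pi$. Letting $\varphi$ run over a bounded orthonormal basis of $L^2(Z)$, we see that $f$ is $\Pi\vee\cZ$-measurable. This proves the first assertion.

Now let $A\in\Pi$, put $\alpha=1_A$, and fix $0<\eps<1/4$. There are a finite observable $\gamma$ on $\widehat\Omega$, a finite set $F\ni e$, and a measurable function $\Phi$ such that
\[H(\gamma)<\eps,\qquad\PP\Big(\alpha(x)\ne\Phi\big(((\gamma,\zeta,u)(g\omega))_{g\in F}\big)\Big)<\eps.\]
A small perturbation of $\gamma$ preserves both inequalities. So we may assume that
\[\gamma(\omega)=\Psi\big(\beta(x),((\zeta,u)(g\omega))_{g\in F'}\big),\]
where $F'$ is finite and $\beta\colon X\to B$ is a finite observable with $\alpha=\pi\circ\beta$.

Give the points of $V_i^2$ and of $V_i$ independent uniform labels in $[0,1]$. For $v\in V_i$, let $u(v)$ be its label and $\zeta(v)$ the label of its second coordinate. For $\phi\colon V_i\to B$, put
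\[\gamma_\phi(v)=\Psi\big(\phi(v),((\zeta,u)(\sigma_i(g)v))_{g\in F'}\big).\]
Call the labelling \emph{good for $\phi$} if the empirical distribution of $\gamma_\phi$ has entropy less than $2\eps$, and
\[\pi(\phi(v))=\Phi\big(((\gamma_\phi,\zeta,u)(\sigma_i(g)v))_{g\in F}\big)\]
for all but a proportion $2\eps$ of the $v$.

These conditions involve finitely many averages over $v$ of bounded functions of $\phi$ and the labels on a neighborhood of $v$ of bounded size. Suppose that $\delta$ is small, $i$ is large, and $\phi\in\AP(\beta,F,\delta,\sigma_i)$. Then the expectations of these averages are close to the corresponding integrals over $\widehat\Omega$. Their variances tend to zero uniformly in $\phi$, since for most pairs $v,v'$ the two neighborhoods have disjoint projections to $V_i^2$. So the labelling is good for $\phi$ with probability at least $1/2$.

Choose one $\phi$ for each $\alpha$-name. Some labelling is good for at least half of the chosen maps. For large $i$ there are at most $e^{3\eps|V_i|}$ possibilities for $\gamma_\phi$, and each determines $\pi\circ\phi$ outside a proportion $2\eps$ of the coordinates. Thus $h_\Sigma(\alpha:X)\le3\eps+H(2\eps,1-2\eps)$. Let $\eps\to0$.
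\end{proof}

We now define the factors which reveal $X$ along sparse cosets of $\Gamma_1$. Fix finite observables $\alpha_1,\alpha_2,\dots$ on $X$, each refining the previous one, which together generate $\cX$. For $t_{n,k}>0$, put
\[\gamma_{n,k}(x,z)=\begin{cases}\alpha_k(x),&\text{if }\zeta(z)<t_{n,k},\\ *,&\text{otherwise.}\end{cases}\]
Choose the $t_{n,k}$ decreasing in $n$, and so small that $H(\gamma_{n,k})\le2^{-n-k}$. Define
\[\cP_n=\cl\Big(\cZ\vee\bigvee_{k\ge1}\langle\gamma_{n,k}\rangle\Big).\]

\begin{lemma}\label{L:Pn}
The $\cP_n$ are closed and decrease to $\Pi\vee\cZ$.
\end{lemma}

\begin{proof}
They decrease because $\gamma_{n+1,k}$ is a function of $\gamma_{n,k}$ and $z$, and they contain $\cl(\cZ)$. A set in $\cP_n$ can be approximated using $\cZ\vee\cU$, an observable of arbitrarily small entropy, and finitely many of the $\gamma_{n,k}$. So it is $2^{-n}$-cheap over $\cZ$. Hence $\bigcap_n\cP_n=\cl(\cZ)$, and Lemma \ref{L:Pi} applies.
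\end{proof}

\section{Orbit Equivalence Consequences of Positive Entropy}

\subsection{Representation Theoretic Preliminaries}

Let $\cP$ be a closed invariant $\sigma$-algebra of $\Omega$, with associated factor $Y$. The algebraic crossed product $\mathcal A=L^\infty(Y)\rtimes_{\rm alg}\Gamma$ acts on
\[\cH=L^2(\Omega)\ominus L^2(Y).\]
It also has a regular representation on $L^2(Y)\otimes\ell^2(\Gamma)$, in which $L^\infty(Y)$ acts on the first factor and $\Gamma$ acts diagonally.

\begin{proposition}\label{P:regular}
As a representation of $\mathcal A$, the space $\cH$ embeds in a multiple of $L^2(Y)\otimes\ell^2(\Gamma)$.
\end{proposition}

\begin{proof}
By Zorn's lemma, $\cH=\cH_s\oplus\cH_c$, where $\cH_c$ embeds in a multiple of the regular representation and $\cH_s$ is disjoint from it (see \cite[Section 4.1]{H1}). In the representation on $\cH\oplus(L^2(Y)\otimes\ell^2(\Gamma))$, the projection onto $\cH_s$ lies in the double commutant of $\mathcal A$. By Kaplansky's density theorem, it is a strong limit of elements of $\mathcal A$ which act as contractions.

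Let $f\in\cH_s$ and $\eps>0$. Choose a simple function $f_1$ with $\|f-f_1\|_2<\eps$, and put $f_0=f_1-\EE(f_1\mid\cP)$. Then $f_0\in\cH$ is bounded and $\|f-f_0\|_2<\eps$. Let $\gamma$ be the observable on $\widehat\Omega$ which equals $f_1$ when $u<t$ and equals $*$ otherwise. Choose $t>0$ so small that $H(\gamma)<\eps$.

By the first paragraph, there is $b=\sum_ga_g\,g\in\mathcal A$ which is a contraction on $\cH$ and satisfies
\[\|bf-f\|_2<\eps,\qquad\|f_0\|_\infty^2\sum_g\|a_g\|_2^2=\|f_0\|_\infty^2\,\|b(1\otimes\delta_e)\|^2<t\eps^2.\]
In particular $\|bf_0-f\|_2<2\eps$. On $\widehat\Omega$, consider
\[\widetilde f(\omega)=\frac1t\sum_g1_{\{u(g^{-1}\omega)<t\}}\,a_g(\omega)f_0(g^{-1}\omega).\]
This function is $\cP\vee\cU\vee\langle\gamma\rangle$-measurable. Conditionally on $\Omega$ its terms are independent and its mean is $bf_0$. Therefore
\[\|\widetilde f-bf_0\|_2^2\le t^{-1}\|f_0\|_\infty^2\sum_g\|a_g\|_2^2<\eps^2,\]
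and $\|\widetilde f-f\|_2<3\eps$.

Since $\eps$ is arbitrary, the preimage under $f$ of any disc whose boundary has null preimage lies in $\cl(\cP)=\cP$. So $f$ is $\cP$-measurable. As $f\in\cH$, we get $f=0$.
\end{proof}

We need the resulting spectral gap with coefficients. Let $\Omega'\to Y$ be any extension, $\cK$ a separable Hilbert space, and $\nu$ a finitely supported probability measure on $\Gamma$. Let $R_g$ be arbitrary measurable maps from $\Omega'$ to the unitary group of $\cK$; no cocycle identity is required. On $L^2(\Omega'\times_Y\Omega;\cK)$ define
\[(T\xi)(\omega',\omega)=\sum_g\nu(g)R_g(\omega')\,\xi(g\omega',g\omega).\]
Let $E$ be the conditional expectation onto $\Omega'$. It commutes with $T$.

\begin{cor}\label{C:Poincare}
Let $\Delta\le\Gamma$ be nonamenable and $1<p<\infty$. There is a finitely supported probability measure $\nu$ on $\Delta$, depending only on $\Delta$ and $p$, for which the following hold.
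\begin{enumerate}[(i)]
\item $\|\xi-E\xi\|_2\le2\|\xi-T\xi\|_2$ for all $\xi\in L^2(\Omega'\times_Y\Omega;\cK)$.
\item If $\cK=L^2(M)$ and the $R_g(\omega')$ are induced by measure-preserving transformations of $M$, then $\|\xi-E\xi\|_p\le4\|\xi-T\xi\|_p$ for all $\xi\in L^p((\Omega'\times_Y\Omega)\times M)$.
\end{enumerate}
In particular, every $\Gamma$-invariant function on $\Omega'\times_Y\Omega$ is a function of $\Omega'$.
\end{cor}

\begin{proof}
The embedding in Proposition \ref{P:regular} commutes with $L^\infty(Y)$. So it is given by an equivariant field of isometries from the fibers of $\cH$ into $\ell^2(\Gamma\times\NN)$. Apply this field to a vector $\xi$ with $E\xi=0$, and let $[\xi](\omega',h)$ be the norm of the component indexed by $h\in\Gamma$. Then $\|[\xi]\|_2=\|\xi\|_2$ and
\[[T\xi](\omega',h)\le\sum_g\nu(g)\,[\xi](g\omega',gh).\]
The diagonal representation on $L^2(\Omega'\times\Gamma)$ is a multiple of $\lambda$. Hence $\|T(1-E)\|\le\|\lambda(\nu)\|$ on $L^2$.

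In case (ii), $T(1-E)$ has norm at most $2$ on $L^1$ and on $L^\infty$. By Riesz--Thorin interpolation and Kesten's theorem, we may choose $\nu$ so that its norm is at most $1/2$ on both $L^2$ and $L^p$. Both inequalities now follow from
\[(1-E)\xi=(1-E)(\xi-T\xi)+T(1-E)(1-E)\xi.\qedhere\]
\end{proof}

\subsection{Comparing Two Copies of a Cocycle}

Fix a cocycle $c\colon\Gamma\times X\to\Lambda$. Since $\cZ\subseteq\cP_n$, the coordinates of a point of $\Omega^k_{\cP_n}$ have the form $\omega_j=(x_j,z)$ with a common $z$. The next lemma holds for every countable $\Lambda$.

\begin{lemma}\label{L:w}
For each $n$ there is a measurable $w_n\colon\Omega^2_{\cP_n}\to\Lambda$ such that
\begin{align}
w_n(g\omega_0,g\omega_1)&=c(g,x_0)\,w_n(\omega_0,\omega_1)\,c(g,x_1)^{-1}\qquad(g\in\Gamma),\label{E:equiv}\\
w_n(\omega_0,\omega_2)&=w_n(\omega_0,\omega_1)\,w_n(\omega_1,\omega_2)\quad\text{on }\Omega^3_{\cP_n},\label{E:chain}
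\end{align}
and $w_n(\omega_1,\omega_0)=w_n(\omega_0,\omega_1)^{-1}$.
\end{lemma}

\begin{proof}
Call a sequence of measurable maps $h_k\colon Z\to\Gamma_2$ \emph{admissible} if $\zeta(h_k(z)z)<t_{n,k}$ for all $k$. Such sequences exist because $\Gamma_2$ is infinite. Fix one, and write $h_k$ for $h_k(z)$.

The function $\alpha_k(h_kx)$ is $\cP_n$-measurable, and $h_kx$ has law $\mu$ because $x$ is independent of $z$. For fixed $g$, the function $c(g,\cdot)$ is a limit in probability of functions of $\alpha_k$. Therefore
\begin{equation}\label{E:approx}
c(g,h_kx)\text{ equals a }\cP_n\text{-measurable function with probability tending to }1\text{ as }k\to\infty.
\end{equation}
For $g\in\Gamma_1$ we have $gz=z$, and $g$ commutes with $h_k$. So
\begin{equation}\label{E:commute}
c(h_k,gx)=c(g,h_kx)\,c(h_k,x)\,c(g,x)^{-1}.
\end{equation}

Put $q_{kl}(\omega)=c(h_k,x)c(h_l,x)^{-1}$. By \eqref{E:commute},
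\[q_{kl}(g\omega)=c(g,h_kx)\,q_{kl}(\omega)\,c(g,h_lx)^{-1}\qquad(g\in\Gamma_1).\]
Let $\xi_{kl}=\delta_{q_{kl}}\in L^2(\Omega;\ell^2(\Lambda))$. By \eqref{E:approx}, there are $\cP_n$-measurable unitaries $R_g$, given by left and right translations and depending on $k,l$, such that $R_g(\omega)\xi_{kl}(g\omega)=\xi_{kl}(\omega)$ with probability tending to $1$ as $k,l\to\infty$. Corollary \ref{C:Poincare}(i), with $\Delta=\Gamma_1$ and $\Omega'=Y$, gives
\[\PP\big(q_{kl}(\omega_0)\ne q_{kl}(\omega_1)\big)=\|\xi_{kl}-\EE(\xi_{kl}\mid\cP_n)\|_2^2\longrightarrow0.\]
Now put
\[v_k(\omega_0,\omega_1)=c(h_k,x_0)^{-1}c(h_k,x_1).\]
The equality $q_{kl}(\omega_0)=q_{kl}(\omega_1)$ is equivalent to $v_k=v_l$. Hence $v_k$ converges in probability, and we let $w_n$ be its limit. By interleaving two admissible sequences, we see that $w_n$ does not depend on the sequence.

Equation \eqref{E:chain} and the inversion formula hold for each $v_k$, so they hold for $w_n$. For $g\in\Gamma_1$, \eqref{E:approx} shows that $c(g,h_kx_0)=c(g,h_kx_1)$ with probability tending to $1$. Together with \eqref{E:commute}, this gives \eqref{E:equiv}. For $g\in\Gamma_2$, the sequence $h_k'(z)=h_k(gz)g$ is admissible, and the associated functions $v_k'$ satisfy
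\[v_k(g\omega_0,g\omega_1)=c(g,x_0)\,v_k'(\omega_0,\omega_1)\,c(g,x_1)^{-1}.\]
This gives \eqref{E:equiv} for $\Gamma_2$, and hence for $\Gamma$.
\end{proof}

We want to let $n\to\infty$. The following lemma supplies the necessary compactness. It makes no integrability assumption, which matters because $c$ is an arbitrary measurable cocycle.

\begin{lemma}\label{L:concentration}
Let $\Delta\le\Gamma$ be nonamenable. Let $G$ be a countable group acting by affine isometries on $L^p(M)$, $1<p<\infty$, with linear part induced by a measure-preserving action on $M$. Let $\kappa\colon\Delta\times X\to G$ and $F_n\colon\Omega^2_{\cP_n}\to L^p(M)$ be measurable. Suppose that for each $g\in\Delta$ the sequence
\[D_{n,g}(\omega_0,\omega_1)=\|F_n(g\omega_0,g\omega_1)-\kappa(g,x_0)\cdot F_n(\omega_0,\omega_1)\|\]
is tight. Then the sequence $\|F_n(\omega_0,\omega_1)-F_n(\omega_0,\omega_2)\|$ on $\Omega^3_{\cP_n}$ is tight.
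\end{lemma}

\begin{proof}
For $L>0$, put $\tau_L(v)=v/\max(L,\|v\|)$. This map is bounded by $1$, is $(2/L)$-Lipschitz, and commutes with linear isometries. Write $y_j=F_n(\omega_0,\omega_j)$ and $\xi=\tau_L(y_2-y_1)$. Let $R_g$ be the inverse of the linear part of $\kappa(g,x_0)$. Pointwise on $\Omega^3_{\cP_n}$,
\[\|R_g(\xi\circ g)-\xi\|\le\min\Big(2,\ \frac2L\big(D_{n,g}(\omega_0,\omega_1)+D_{n,g}(\omega_0,\omega_2)\big)\Big).\]
The right-hand side tends to $0$ in $L^p$ as $L\to\infty$, uniformly in $n$.

Apply Corollary \ref{C:Poincare}(ii), with $\Omega'$ the space of pairs $(\omega_0,\omega_1)$. We get $\|\xi-E\xi\|_p\to0$ as $L\to\infty$, uniformly in $n$. So, given $\eps>0$, there is an $L$ such that for every $n$, on $\Omega^4_{\cP_n}$,
\begin{equation}\label{E:angle}
\|\tau_L(y_2-y_1)-\tau_L(y_3-y_1)\|\le\tfrac12
\end{equation}
with probability at least $1-\eps$. By exchangeability, with probability at least $1-3\eps$ the corresponding inequality holds at all three vertices of the triangle $y_1,y_2,y_3$.

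We claim that on this event every side has length at most $L$. Relabel the vertices so that $v=y_2-y_1$ and $v'=y_3-y_1$ satisfy $\|v\|\le\|v'\|\le\|v-v'\|$. Suppose $\|v'\|>L$, and put $a=\max(L,\|v\|)$. Then
\[v-v'=a\big(\tau_L(v)-\tau_L(v')\big)-(\|v'\|-a)\,\tau_L(v').\]
By \eqref{E:angle}, $\|v-v'\|\le\|v'\|-a/2$, which is a contradiction. Hence $\|v\|\le\|v'\|\le L$, and \eqref{E:angle} gives $\|v-v'\|\le L/2$.
\end{proof}

\begin{proposition}\label{P:tight}
Under each of the assumptions (a), (b), (c) of Theorem \ref{T:main}, the sequence $(w_n)$ is tight.
\end{proposition}

\begin{proof}
In case (a), let $\Lambda$ act properly on $L^p(M)$. Apply Lemma \ref{L:concentration} with $\Delta=\Gamma_1$, $\kappa=c$ and $F_n=w_n\cdot0$. By \eqref{E:equiv}, $D_{n,g}=\|c(g,x_1)^{-1}\cdot0\|$, whose law does not depend on $n$. By \eqref{E:chain},
\[\|F_n(\omega_0,\omega_1)-F_n(\omega_0,\omega_2)\|=\|w_n(\omega_1,\omega_2)\cdot0\|.\]
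So $(w_n)$ is tight by properness.

In cases (b) and (c), we transfer the problem from $\Lambda$ to $\Gamma$. Define $\theta_n(\omega_0,\omega_1)\in X$ and $d_n(\omega_0,\omega_1)\in\Gamma$ by
\[\theta_n=w_n^{-1}\cdot x_0=d_nx_0.\]

\emph{Step 1: $\theta_n$ has law $\mu$.} We have $d_n(\omega_0,\omega_1)=g$ exactly when $w_n(\omega_0,\omega_1)=c(g,x_0)^{-1}$. By \eqref{E:equiv}, this is equivalent to
\[w_n(g\omega_1,g\omega_0)=c(g,x_1)=c(g^{-1},gx_1)^{-1},\]
that is, to $d_n(g\omega_1,g\omega_0)=g^{-1}$. By invariance of the measure,
\[\PP(\theta_n\in A)=\sum_g\PP\big(d_n(\omega_0,\omega_1)=g,\ gx_0\in A\big)=\sum_g\PP\big(d_n(\omega_1,\omega_0)=g^{-1},\ x_0\in A\big)=\mu(A).\]

\emph{Step 2: the increments of $d_n$ are tight.} Fix $g\in\Gamma$. Equation \eqref{E:equiv} gives $\theta_n\circ g=c(g,x_1)\cdot\theta_n$. Define $a_{n,g}\in\Gamma$ by $a_{n,g}\theta_n=c(g,x_1)\cdot\theta_n$. The laws of $c(g,x_1)$ and of $\theta_n$ do not depend on $n$, so $(a_{n,g})_n$ is tight. By freeness,
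\begin{equation}\label{E:d}
d_n\circ g=a_{n,g}\,d_n\,g^{-1}.
\end{equation}

\emph{Step 3: the sequence $b_n=d_n(\omega_0,\omega_2)d_n(\omega_0,\omega_1)^{-1}$ is tight.} In case (b), let $\Gamma$ act properly on $L^p(M)$. Apply Lemma \ref{L:concentration} with $\Delta=\Gamma_1$, $\kappa(g,x)=g$ and $F_n=d_n^{-1}\cdot0$. By \eqref{E:d}, $D_{n,g}=\|a_{n,g}^{-1}\cdot0\|$ is tight. The lemma shows that $\|b_n\cdot0\|$ is tight, and so $b_n$ is tight.

In case (c), use superscripts for the two components of an element of $\Gamma$. Let $\Phi$ be a coarse embedding of $\Gamma_2$ into $\ell^2(\NN)$. For $g\in\Gamma_1$, equation \eqref{E:d} gives $d_n^{(2)}\circ g=a_{n,g}^{(2)}d_n^{(2)}$. So Lemma \ref{L:concentration} applies with $\Delta=\Gamma_1$, with $G$ trivial, and with $F_n=\Phi((d_n^{(2)})^{-1})$. It shows that $b_n^{(2)}$ is tight. The same argument with $\Delta=\Gamma_2$ shows that $b_n^{(1)}$ is tight.

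\emph{Step 4: conclusion.} By \eqref{E:chain},
\[b_n\theta_n(\omega_0,\omega_1)=\theta_n(\omega_0,\omega_2)=w_n(\omega_1,\omega_2)^{-1}\cdot\theta_n(\omega_0,\omega_1).\]
Hence $w_n(\omega_1,\omega_2)^{-1}=c(b_n,\theta_n(\omega_0,\omega_1))$. This is tight by Steps 1 and 3.
\end{proof}

\subsection{Proofs of the Main Applications}

From now on $Y$ denotes the factor of $X$ associated with $\Pi$, and $\mu=\int\mu_y\,dy$ is the disintegration over $Y$. Let $\Fin(\Lambda)$ be the set of nonempty finite subsets of $\Lambda$.

By Lemma \ref{L:Pi}, $\Pi\vee\cZ$ is closed. Apply the last assertion of Corollary \ref{C:Poincare} to it, with the extension $\Omega'\times Z$. We find that
\begin{equation}\label{E:wm}
\text{for every extension }\Omega'\to Y,\text{ invariant functions on }\Omega'\times_YX\text{ are functions of }\Omega'.
\end{equation}

\begin{lemma}\label{L:untwist}
Suppose that $X$ is ergodic, and that $W\colon X\times_YX\to\Fin(\Lambda)$ is measurable and satisfies
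\[W(gx,gx')=c(g,x)\,W(x,x')\,c(g,x')^{-1}\qquad(g\in\Gamma).\]
Then there are a finite subgroup $K\le\Lambda$ and a measurable $f\colon X\to\Lambda$ such that $c^f$ takes values in $N(K)$, and $c^f(g,\cdot)K$ is $\Pi$-measurable for every $g$.
\end{lemma}

\begin{proof}
Let $C$ be the countable set $\Fin(\Lambda)^k$ modulo simultaneous left translation. For $x,x_1,\dots,x_k$ conditionally independent over $Y$, let $\varphi(x;x_1,\dots,x_k)\in C$ be the class of $(W(x,x_j))_{j\le k}$. Applying $g$ to all the variables changes $\varphi$ by a permutation of $C$ which depends only on $g$ and $x_1,\dots,x_k$.

So, for another conditionally independent copy $\tilde x$, the event
\[\varphi(x;x_1,\dots,x_k)=\varphi(\tilde x;x_1,\dots,x_k)\]
is invariant. By two applications of \eqref{E:wm}, its conditional probability given $x_1,\dots,x_k$ is $0$ or $1$. This probability is positive because $C$ is countable. So the event has full measure.

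Now take an infinite conditionally independent sequence $(x_j)$. The sets
\[\{s\in\Lambda:W(x,x_j)=sW(\tilde x,x_j)\text{ for all }j\le k\}\]
are finite, nonempty and decreasing in $k$. Hence some $s$ works for all $j$. For fixed $x,\tilde x$ and $s$, this has probability zero unless $W(x,\cdot)=sW(\tilde x,\cdot)$ holds $\mu_y$-almost everywhere. Since $\Lambda$ is countable, we conclude that for almost every $y$ and $\mu_y^2$-almost every $(x,\tilde x)$, the functions $W(x,\cdot)$ and $W(\tilde x,\cdot)$ differ by a constant left translation.

Select a typical $\tilde x$ measurably in $y$. This gives measurable maps $W_0\colon X\to\Fin(\Lambda)$ and $f\colon X\to\Lambda$ with
\[W(x,x')=f(x)W_0(x')\quad\text{on }X\times_YX.\]
The group $K_y=\{s:sW_0=W_0\ \ \mu_y\text{-almost everywhere}\}$ is finite. The equivariance of $W$ becomes
\[c^f(g,x)\,W_0(x')=W_0(gx')\,c(g,x').\]
The right-hand side does not involve $x$, so the coset $c^f(g,x)K_y$ depends only on $y$. Comparing the left stabilizers of the two sides gives
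\[c^f(g,x)K_yc^f(g,x)^{-1}=K_{gy}.\]
By ergodicity, the conjugacy class of $K_y$ is constant. Multiply $W_0$ on the left by a suitable function of $y$, and adjust $f$ accordingly. Then $K_y$ equals a fixed group $K$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $m_n$ be the law of $(x_0,x_1,w_n(\omega_0,\omega_1))$ on $X\times X\times\Lambda$. Let $m$ be the measure of $X\times_YX$. By Lemma \ref{L:Pn} and martingale convergence, for measurable $A,A'\subseteq X$,
\[m_n(A\times A'\times\Lambda)=\int\EE(1_A\mid\cP_n)\,\EE(1_{A'}\mid\cP_n)\longrightarrow m(A\times A').\]

The measure algebra of $X$ is separable, and both $X$-marginals of $m_n$ equal $\mu$. So, along a subsequence, $m_n(A\times A'\times\{s\})$ converges for all $A,A'$ and $s$. For each $s$ the limit is a finitely additive function on rectangles which is dominated by $m$. It therefore has the form $\int_{A\times A'}P_s\,dm$ with $0\le P_s\le1$. By Proposition \ref{P:tight}, $\sum_sP_s=1$ almost everywhere.

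Fix $g\in\Gamma$, and suppose that $c(g,\cdot)$ takes the constant values $r$ on $A$ and $r'$ on $A'$. By \eqref{E:equiv},
\[m_n(A\times A'\times\{s\})=m_n(gA\times gA'\times\{rsr'^{-1}\}).\]
Passing to the limit gives
\[P_{c(g,x)sc(g,x')^{-1}}(gx,gx')=P_s(x,x').\]
Let $W(x,x')$ be the finite set of $s$ at which $P_s(x,x')$ is largest. Then Lemma \ref{L:untwist} applies to $W$. By Lemma \ref{L:Pi}, $\Pi$ is contained in the outer Pinsker factor, and the theorem follows.
\end{proof}

Suppose now that $X$ has completely positive outer entropy. Then $\Pi$ is trivial, so $\cZ$ is closed. By Proposition \ref{P:regular} and Fell absorption, $L^2(X)\ominus\mathbb C1$ embeds in a multiple of $\lambda$. Thus $X$ is mixing, as in \cite{H1}. Theorem \ref{T:main} applies, and $\rho(g)=c^f(g,x)K$ does not depend on $x$. So $\rho$ is a homomorphism $\Gamma\to N(K)/K$. If $\Lambda$ is torsion-free then $K$ is trivial, which proves Corollary \ref{C:cocycle}.

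\begin{proof}[Proof of Corollary \ref{C:OE}]
Every $g\ne e$ has infinite order. Since $X$ is mixing and nontrivial, the fixed point set of $g$ is null. So the action is free.

Let $c$ come from an orbit equivalence with a free action of $\Lambda$, and let $K,f,\rho$ be as above. Give $X\times\Lambda$ the product of $\mu$ and counting measure, and let $\Gamma$ act by $g(x,s)=(gx,c(g,x)s)$. The map $g\mapsto c(g,x)$ is a bijection $\Gamma\to\Lambda$. Hence $X\times\{e\}$ is a fundamental domain, of measure $1$. The map
\[q\colon X\times\Lambda\to K\backslash\Lambda,\qquad q(x,s)=Kf(x)^{-1}s,\]
satisfies $q\circ g=\rho(g)q$, and each of its fibers has measure $|K|$.

The group $\ker\rho$ preserves a fiber, and acts on this set of finite positive measure with a fundamental domain. So $\ker\rho$ is finite, and therefore trivial. Thus $\Gamma$ acts freely on $K\backslash\Lambda$, say with $N$ orbits. Taking one fiber over each orbit gives a fundamental domain for $\Gamma$ in $X\times\Lambda$. Hence $N|K|=1$. So $K$ is trivial and $\rho\colon\Gamma\to\Lambda$ is an isomorphism.

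Finally, $\psi(x)=f(x)^{-1}\cdot x$ satisfies $\psi(gx)=\rho(g)\cdot\psi(x)$. It maps each orbit bijectively onto itself, so it preserves $\mu$. It is the required conjugacy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:W}]
Popa and Vaes \cite{PV} proved that, for every free ergodic action of a finite product of non-elementary hyperbolic groups, $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy. By Singer's theorem \cite{Sing}, an isomorphism with the crossed product of another free action therefore yields an orbit equivalence. Since $\Gamma$ is torsion-free and $L^p$-proper, Corollary \ref{C:OE} applies.
\end{proof}

\section{Completely Positive Entropy in the Presence of Property (T)}

In this section we prove Theorem \ref{T:Kazhdan}. Now $\Gamma$ is any infinite Kazhdan group, and the finite groups $V_n$ are the quotients which define $\Sigma$.

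\subsection{The Construction}

Put $\delta=1/50$. By property (T), there are $s_1,\dots,s_d\in\Gamma$, with repetitions allowed, such that
\begin{equation}\label{E:gap}
\Big\|\frac1d\sum_{j=1}^d\pi(s_j)\Big\|\le\frac\delta2
\end{equation}
for every unitary representation $\pi$ without nonzero invariant vectors. By repeating the list we may take $d$ as large as we like. The Gilbert--Varshamov bound then gives a subspace $C_0\subseteq\FF_2^d$ of dimension at least $3d/4$ in which every nonzero vector has at least $\delta d$ nonzero entries.

For a $\Gamma$-set $V$, put
\[C(V)=\{y\colon V\to\FF_2^d\ :\ y(v)\in C_0\text{ and }(y_j(s_jv))_{j\le d}\in C_0\text{ for all }v\in V\}.\]
Counting equations gives $\dim C(V_n)\ge d|V_n|/2$. The group $\Gamma$ acts on $(\FF_2^d)^\Gamma$ by $(gy)(v)=y(vg)$, and this action preserves $C(\Gamma)$.

The dual of $(\FF_2^d)^\Gamma$ is the module $R$ of finitely supported functions $\chi\colon\Gamma\to\FF_2^d$. Each $\chi\in R$ defines a linear map $C(V_n)\to\FF_2^{V_n}$ by
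\[\chi(y)(v)=\sum_g\chi(g)\cdot y(gv).\]
Pass to a subsequence along which
\[r(\chi)=\lim_n\frac{\dim\chi(C(V_n))}{|V_n|}\]
exists for every $\chi$. This is harmless, since $h_\Sigma$ is defined by a limit superior.

The function $r$ is subadditive and translation invariant, so $I=\{\chi:r(\chi)=0\}$ is a submodule. It contains the equations which define $C(\Gamma)$. It is proper, because $\dim C(V_n)\ge d|V_n|/2$ forces some coordinate functional to have $r>0$. We set
\[A=R/I,\qquad X=I^\perp\subseteq C(\Gamma).\]

\subsection{Proof of Theorem \ref{T:Kazhdan}}

\emph{Step 1: a finite model of the Haar measure.} Enumerate $I$, and let $C_n\subseteq C(V_n)$ be the common kernel of its first $k_n$ elements. Let $k_n\to\infty$ so slowly that $C_n$ has codimension $o(|V_n|)$ in $C(V_n)$. Let $y$ be uniformly random in $C_n$.

Fix $\chi\notin I$. We claim that for large $n$ and every event $\mathcal E$ of positive probability,
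\begin{equation}\label{E:bias}
\frac1{|V_n|}\sum_{v\in V_n}\Big|\EE\big((-1)^{\chi(y)(v)}\mid\mathcal E\big)\Big|\le\Big(\frac{4\log(1/\PP(\mathcal E))}{r(\chi)|V_n|}\Big)^{1/2}.
\end{equation}
Indeed, $\dim\chi(C_n)\ge r(\chi)|V_n|/2$ for large $n$. So there is a set $J\subseteq V_n$ of at least this size on which the bits $\chi(y)(v)$ are independent and fair. Conditioned on $\mathcal E$, their joint law has relative entropy at most $\log(1/\PP(\mathcal E))$ with respect to the uniform law. By superadditivity of relative entropy and Pinsker's inequality,
\[\sum_{v\in J}\big|\EE\big((-1)^{\chi(y)(v)}\mid\mathcal E\big)\big|^2\le2\log(1/\PP(\mathcal E)).\]
The space $\chi(C_n)$ is invariant under right translation by the group $V_n$. So the same bound holds for every right translate of $J$. Averaging over the translates and applying Cauchy--Schwarz proves \eqref{E:bias}.

Apply \eqref{E:bias} to the events that the average over $v$ of $(-1)^{\chi(y)(v)}$ is greater than $\eps$, or less than $-\eps$. We see that this average tends to $0$ in probability. For $\chi\in I$ it equals $1$ for large $n$. Hence the empirical distribution of the points
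\[y^v=(y(gv))_{g\in\Gamma}\in(\FF_2^d)^\Gamma,\qquad v\in V_n,\]
converges weakly, in probability, to the Haar measure $\mu$ of $X$.

\emph{Step 2: proof of (i).} Let $\alpha$ be a nonconstant finite observable. Some atom $D$ of $\alpha$ and some $\chi\notin I$ satisfy
\[\kappa=\int_D(-1)^{\langle\chi,x\rangle}\,d\mu(x)\ne0.\]
Suppose that $h_\Sigma(\alpha:X)\le0$, and fix $\eps>0$. There are $\beta,F,\delta'$ such that for large $n$ the set $\AP(\beta,F,\delta',\sigma_n)$ yields at most $e^{\eps|V_n|}$ $\alpha$-names.

Choose a function $\widetilde\beta$ of finitely many coordinates which agrees with $\beta$ outside a set of sufficiently small $\mu$-measure. Put $\phi(v)=\widetilde\beta(y^v)$. Let $a(v)\in\{0,1\}$ record whether $\pi(\phi(v))$ is the value of $\alpha$ on $D$. By Step 1, with probability tending to $1$ we have $\phi\in\AP(\beta,F,\delta',\sigma_n)$ and
\[\Big|\frac1{|V_n|}\sum_va(v)(-1)^{\chi(y)(v)}-\kappa\Big|<\frac{|\kappa|}2.\]
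So, for large $n$, there is an event $\mathcal E$ of probability at least $e^{-2\eps|V_n|}$ on which this inequality holds with one fixed word $a$. Now \eqref{E:bias} gives $|\kappa|/2\le(8\eps/r(\chi))^{1/2}$. This is false for small $\eps$, which proves (i).

\emph{Step 3: there are no sparse invariant measures.} We use the distance estimate for expander codes \cite{SS}. Let $m\ne\delta_0$ be an ergodic invariant probability measure on $X$. Put
\[D=\{x:x(e)\ne0\},\qquad D'=\{x:(x_j(s_j))_{j\le d}\ne0\},\qquad M=\max(m(D),m(D'))>0,\]
and let
\[b=\frac1d\sum_jm\{x:x_j(e)\ne0\}=\frac1d\sum_jm\{x:x_j(s_j)\ne0\}.\]
The distance of $C_0$ gives $b\ge\delta M$. If $x_j(s_j)\ne0$, then $x\in D'\cap s_j^{-1}D$. So \eqref{E:gap}, applied to $L^2(m)\ominus\mathbb C1$, gives
\[\delta M\le b\le\frac1d\sum_jm(D'\cap s_j^{-1}D)\le M^2+\frac\delta2M.\]
Thus $M\ge\delta/2$, and
\begin{equation}\label{E:sparse}
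m(D)\ge b\ge\delta^2/2.
\end{equation}

\emph{Step 4: proof of (ii).} We use spectral measures, as in \cite{Bur}. Consider a unitary representation of $A\rtimes\Gamma$ with almost invariant vectors. Since $\Gamma$ has property (T), there are $\Gamma$-invariant unit vectors $\xi_k$ which are almost invariant under the $d$ characters $x\mapsto(-1)^{x_j(e)}$.

The spectral measures $m_k$ of these vectors are $\Gamma$-invariant probability measures on $X$ with $m_k(D)\to0$. By \eqref{E:sparse} and the ergodic decomposition, $m_k(\{0\})\to1$. So, for large $k$, the projection of $\xi_k$ onto the $A$-invariant vectors is nonzero. This projection is invariant under $A\rtimes\Gamma$.

\emph{Step 5: proof of (iii).} Let $(x,x')$ be an ergodic self-joining with $\PP(x(e)\ne x'(e))<\delta^2/2$. Applying \eqref{E:sparse} to the law of $x-x'$ gives $x=x'$. So the diagonal is isolated.

A nontrivial factor of a Bernoulli shift does have non-diagonal ergodic self-joinings which converge to the diagonal. They are obtained by resampling each coordinate of the Bernoulli shift independently with small probability. Hence $X$ is not such a factor. \qed

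\begin{thebibliography}{99}

\bibitem{ABS} T. Austin, L. Bowen and C. Shriver, \emph{Algebraic dynamical systems from LDPC codes satisfy a strong negation of the weak Pinsker property}, preprint, 2023.

\bibitem{Bow} L. Bowen, \emph{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BTD} L. Bowen and R. Tucker-Drob, \emph{Superrigidity, measure equivalence, and weak Pinsker entropy}, Groups Geom. Dyn. 16 (2022).

\bibitem{Bur} M. Burger, \emph{Kazhdan constants for $SL(3,\mathbb Z)$}, J. Reine Angew. Math. 413 (1991).

\bibitem{Dri} D. Drimbe, \emph{Cocycle and orbit equivalence superrigidity for coinduced actions}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{Fur} A. Furman, \emph{On Popa's cocycle superrigidity theorem}, Int. Math. Res. Not. (2007).

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 101 (2005).

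\bibitem{H1} B. Hayes, \emph{Polish models and sofic entropy}, arXiv:1411.1510.

\bibitem{H2} B. Hayes, \emph{Mixing and spectral gap relative to Pinsker factors for sofic groups}, arXiv:1509.07839.

\bibitem{Kerr1} D. Kerr, \emph{Sofic measure entropy via finite partitions}, Groups Geom. Dyn. 7 (2013).

\bibitem{Kerr2} D. Kerr, \emph{Bernoulli actions of sofic groups have completely positive entropy}, Israel J. Math. 202 (2014).

\bibitem{KL} D. Kerr and H. Li, \emph{Entropy and the variational principle for actions of sofic groups}, Invent. Math. 186 (2011).

\bibitem{KL2} D. Kerr and H. Li, \emph{Entropy, products, and bounded orbit equivalence}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{MS} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. 164 (2006).

\bibitem{OW} D. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions. I. The Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980).

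\bibitem{PS} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem{P06} S. Popa, \emph{Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions}, J. Inst. Math. Jussieu 5 (2006).

\bibitem{P07} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. 170 (2007).

\bibitem{P08} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\bibitem{PV} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem{Sch} K. Schmidt, \emph{The cohomology of higher-dimensional shifts of finite type}, Pacific J. Math. 170 (1995).

\bibitem{Sew1} B. Seward, \emph{The Koopman representation and positive Rokhlin entropy}, Int. Math. Res. Not. (2023).

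\bibitem{Sew2} B. Seward, \emph{Positive entropy actions of countable groups factor onto Bernoulli shifts}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Sing} I. M. Singer, \emph{Automorphisms of finite factors}, Amer. J. Math. 77 (1955).

\bibitem{SS} M. Sipser and D. Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory 42 (1996).

\bibitem{Yu} G. Yu, \emph{Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces}, Geom. Funct. Anal. 15 (2005).

\end{thebibliography}

\end{document}
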